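\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\bW}{\mathbf W}
\newcommand{\bY}{\mathbf Y}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\setlist{itemsep=0.1em, topsep=0.2em}

\title{An optimal container lemma and the Campos--Cheng conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

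\begin{document}
\maketitle

\begin{abstract}
How unlikely is it that a $p$-random set contains no edge of a given hypergraph? Janson's inequality, the K\L R conjecture and hypergraph containers address this question when the edges are small. The Park--Pham theorem allows edges of any size, but only locates the point where the probability drops below a constant. Campos and Cheng conjectured a common generalisation: if all edges have size at most $r$ then, up to changing $p$ by a factor of order $\log r$, the exponent of the probability is the weight of a cheapest cover of the hypergraph. We prove this conjecture. The main step is a container lemma which loses only a factor of $O(\log r)$, and this is best possible. The proof is by induction on $r$ and uses no earlier container or threshold theorem.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $\cH$ be a hypergraph on a set $V$ of $n$ vertices, and let $V_p$ be the random set which includes each vertex independently with probability $p$. Much of probabilistic combinatorics rests on upper bounds for the probability that $V_p$ is \emph{independent}, that is, contains no edge of $\cH$. If $V = E(K_N)$ and $\cH$ consists of the copies of a graph $H$, for instance, this is the probability that $G_{N,p}$ is $H$-free. Following a question of Campos and Samotij \cite{CS}, Campos and Cheng \cite[Conjecture 1.3]{CC} conjectured that a single parameter governs this probability in every hypergraph. Let us recall what is known, writing $r$ for the size of a largest edge.
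\begin{itemize}
\item Janson's inequality \cite{Jan} gives exponentially small bounds through a second moment computation. In general it determines the exponent only up to changing $p$ by a factor of order $r^2$ (see \cite{CS}).
\item The conjecture of Kohayakawa, \L uczak and R\"odl \cite{KLR}, or K\L R, asks for a superexponentially small bound for evenly distributed $H$-free graphs. Balogh, Morris and Samotij \cite{BMS} and Saxton and Thomason \cite{ST} proved it using hypergraph containers, and Nenadov \cite{Nen} found a direct inductive proof. These arguments are designed for bounded $r$. The dependence of the container lemma on $r$ was later made polynomial by Balogh and Samotij \cite{BS} and quadratic by Campos and Samotij \cite{CS}.
\item The Kahn--Kalai conjecture \cite{KK}, proved by Park and Pham \cite{PP} after work of Frankston, Kahn, Narayanan and Park \cite{FKNP}, loses only a factor of $\log r$. However, the failure probability it provides, even in the refined form of Bell \cite{Bell}, is too large for a union bound over colourings or subgraphs.
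\item Campos and Cheng \cite{CC} obtained a container lemma which loses a factor of $\log n \cdot \log r$, and another which loses a factor of $r$. Their results have already led to new bounds on size-Ramsey numbers \cite{CDMM} and on universality in random graphs \cite{CMMR}.
\end{itemize}

To state the conjecture we need one definition. Throughout, edges of hypergraphs are nonempty, a hypergraph is \emph{$r$-bounded} if all its edges have size at most $r$, and $\log$ is to the base $2$.

\begin{definition}
A \emph{cover} of $\cH$ is a family $\cG$ of nonempty subsets of $V$ such that each edge of $\cH$ contains a member of $\cG$. For $q > 0$, the \emph{$q$-weight} of a family $\cG$ is $w_q(\cG) = \sum_{T \in \cG} q^{|T|}$, and $\tau_q(\cH)$ is the smallest $q$-weight of a cover of $\cH$.
\end{definition}

One way for $V_p$ to be independent is to avoid every member of a cover. By Harris's inequality, for $p < 1$ this gives
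\begin{equation} \label{eq:harris}
    \Pr[V_p \text{ is independent}] \ge \exp\left( - \frac{\tau_p(\cH)}{1-p} \right).
\end{equation}
Our main result is that, apart from a logarithmic change in $p$, this is always the most likely way.

\begin{theorem}[Campos--Cheng conjecture, with a sharp constant]
\label{thm:prob}
For every $\eps > 0$ there exists $K$ such that the following holds. If $r \ge 2$, $\cH$ is an $r$-bounded hypergraph, $q > 0$ and $K q \log r \le p \le 1$, then
$$
    \Pr[V_p \text{ is independent}] \le \exp\left( - (1 - \eps) \, \frac{p}{q} \, \tau_q(\cH) \right).
$$
\end{theorem}

The conjecture in \cite{CC} is this statement with $1/4$ in place of $1 - \eps$, for $\tau_q(\cH) \ge 4\delta q n$ with $q < \delta < 1/2$. (For $r = 1$ it is trivial.) The best previous result \cite[Theorem 1.2]{CC} requires $p/q$ to be of order at least $\delta^{-1} \log(1/\delta) \log n \log r$. The dependence on $\delta$ is a serious restriction, as $\delta$ is polynomially small in $n$ for problems about spanning subgraphs. For example, as explained in \cite{CC}, Campos, Morris, Morris and Riordan \cite{CMMR} showed that the conjecture implies that the threshold for $G_{N,p}$ to contain all $N$-vertex graphs of maximum degree $\Delta$ is $N^{-2/(\Delta+1) + o(1)}$.

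The case $\tau_q(\cH) \ge 1/2$ of Theorem \ref{thm:prob} contains the Park--Pham theorem. To get more, it suffices to find a random edge $A$ with $\Pr[T \subseteq A] \le q^{|T|}/t$ for all nonempty $T$, since then $\tau_q(\cH) \ge t$.

The theorem is sharp in two respects. Hypergraphs whose edges are single vertices show that $1 - \eps$ cannot be replaced with a constant larger than $1$. To see that $\log r$ is needed, split $V$ into $r$ parts of size $1/q$, for a small $q$, and let $\cH$ consist of all transversals. A random transversal shows that $\tau_q(\cH) \ge 1$, yet for $p \le (q \ln r)/4$ the set $V_p$ misses a part with probability at least $1 - e^{-\sqrt r}$.

We deduce Theorem \ref{thm:prob} from the following container lemma.

\begin{theorem}[Optimal container lemma]
\label{thm:containers}
Let $r \ge 2$, $q > 0$ and $0 < \eps < 1$, and let $\cH$ be an $r$-bounded hypergraph on a set $V$ of $n$ vertices. There exist a family $\cS$ of subsets of $V$, each of size at most
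$$
    2^{23} \eps^{-1} q n \log r,
$$
and a set $C(S) \subseteq V$ for each $S \in \cS$, such that:
\begin{enumerate}[(i)]
    \item for every independent set $I$ there is $S \in \cS$ with $S \subseteq I \subseteq C(S)$;
    \item for every $S \in \cS$, the induced hypergraph $\cH[C(S)]$ has a cover of $q$-weight at most $\eps q |C(S)|$, all of whose members have size at least $2$.
\end{enumerate}
\end{theorem}

This removes the factor $\log n$ from \cite[Theorem 1.1]{CC}, which was also posed there as an open problem. The passage to Theorem \ref{thm:prob} costs only a constant factor, so the example above shows that $\log r$ cannot be replaced with a function of smaller order here either.

As a consequence, the K\L R phenomenon holds in arbitrary hypergraphs, at the price of one logarithm of the edge size. Let $\cQ$ be a family of nonempty subsets of $V$. We say that $I \subseteq V$ is \emph{$(\cQ, \lambda)$-lower-regular} if $|I \cap Q| \ge \lambda |I||Q|/n$ for all $Q \in \cQ$. Given a function $\delta$, we say that $C \subseteq V$ is \emph{$(\cQ, \delta)$-dense} if $|C \cap Q| \ge \delta(|Q|/n) |Q|$ for all $Q \in \cQ$.

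\begin{corollary} \label{cor:KLR}
For all $\lambda, \beta \in (0,1]$ there is a function $\delta \colon (0,1] \to (0,1)$ such that for every $\eps \in (0,1)$ there exists $K$ with the following property. Let $r \ge 2$ and $q > 0$, let $\cH$ be an $r$-bounded hypergraph on $n$ vertices, and let $\cQ$ be a family of sets of at least $\eps n$ vertices. Suppose that $\tau_q(\cH[C]) > \eps q n$ for every $(\cQ, \delta)$-dense set $C$. If $m \ge K q n \log r$, then at most $\beta^m \binom{n}{m}$ sets of size $m$ are both $(\cQ, \lambda)$-lower-regular and independent.
\end{corollary}

The K\L R conjecture corresponds to the case where $\cH$ consists of the copies of a fixed graph $H$ in its complete blow-up, and $\cQ$ of the large complete bipartite subgraphs. The point of Corollary \ref{cor:KLR} is that $K$ does not depend on $r$. Its derivation is routine and is given in the appendix.

\section{Preliminaries}
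\label{sec:preliminaries}

A \emph{down-set} is a nonempty family $\cD$ of subsets of $V$ which is closed under taking subsets. For $U \in \cD$, let
$$
    \cD_U = \{ B \subseteq V \colon B \cup U \in \cD \}.
$$
This is again a down-set. Note that we allow $B$ to intersect $U$. A set $T \subseteq V$ with $T \cup U \notin \cD$ is called a \emph{conflict} for $U$. The empty set is never a conflict, and a conflict for $U$ remains one when $U$ grows.

\subsection{Sprinkling inside a down-set}

We reveal a random set in rounds, conditioning in each round on staying inside $\cD$. The use of the hard-core model to build containers goes back to Campos and Samotij \cite{CS}, and a multi-round version appears in \cite{CC}.

\begin{definition} \label{def:process}
A \emph{schedule} is a finite, possibly empty, sequence $(\lambda_1, \ldots, \lambda_k)$ of positive reals, and its \emph{cost} is $\lambda_1 + \dots + \lambda_k$. To \emph{run the schedule in $\cD$} is to choose sets $W_1, \ldots, W_k$ one after another as follows. In round $i$, with $U = W_1 \cup \dots \cup W_{i-1}$, each $B \in \cD_U$ is chosen as $W_i$ with probability
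$$
    \lambda_i^{|B|} / \Phi_i(U), \qquad \text{where} \quad \Phi_i(U) = \sum_{B' \in \cD_U} \lambda_i^{|B'|}.
$$
We call $\bW = (W_1, \ldots, W_k)$ the \emph{outcome}, and write $W$ for its union.
\end{definition}

The possible outcomes are exactly the sequences whose union lies in $\cD$. Conditioned on some initial rounds with union $U$, the remaining rounds are a run of the remaining schedule in $\cD_U$. We need only two further properties.

\begin{lemma} \label{lemma:process}
Run a schedule $(\lambda_1, \ldots, \lambda_k)$ in a down-set $\cD$.
\begin{enumerate}[(a)]
    \item \label{item:size} $\E|W| \le (\lambda_1 + \dots + \lambda_k) n$.
    \item \label{item:insert} If $\bW$ and $\bW'$ are possible outcomes with $W_i \subseteq W_i'$ for all $i < k$, then
    $$
        \Pr[\bW'] \ge \Pr[\bW] \prod_{i = 1}^k \lambda_i^{|W_i'| - |W_i|}.
    $$
\end{enumerate}
\end{lemma}
\begin{proof}
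Deleting a vertex $x$ maps the members of $\cD_U$ containing $x$ injectively into $\cD_U$, and divides their probabilities by $\lambda_i$. Hence $\Pr[x \in W_i] \le \lambda_i$, which gives \ref{item:size}. If $U \subseteq U'$ then $\cD_{U'} \subseteq \cD_U$, and so $\Phi_i(U') \le \Phi_i(U)$. Each denominator in $\Pr[\bW']$ is therefore at most the corresponding one in $\Pr[\bW]$, which gives \ref{item:insert}.
\end{proof}

Part \ref{item:insert} places no condition on the last round, so there we may both add and remove vertices.

\subsection{Summing over small sets}

For $p > 0$ and $0 < \theta \le 1$ we have
\begin{equation} \label{eq:sum}
    \sum_{S \subseteq V,\ |S| \le \theta p n} p^{|S|} \le \theta^{-\theta p n} \sum_{S \subseteq V} (\theta p)^{|S|} \le (e/\theta)^{\theta p n}.
\end{equation}
Note that $(e/\theta)^\theta \to 1$ as $\theta \to 0$.

\section{Containers via induction}
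\label{sec:induction}

The argument of Park and Pham \cite{PP} reveals a random set $W$ and considers the minimal sets $T$ which complete an edge together with $W$. The pair $(W, T)$ can be recovered from $W \cup T$ and $r$ additional bits, and this forces the large sets $T$ to have small total weight. One round thus halves the size of the edges which remain to be covered, and $\log r$ rounds suffice.

We show that halving is still possible when the random set has to stay inside an arbitrary down-set. The minimal non-members of this down-set may be far larger than $r$. This generality is what later allows us to discard unwanted sets $W$ freely.

\begin{theorem} \label{thm:halving}
Let $h = 2^{16}$. For every integer $r \ge 1$ and every $s > 0$ there is a schedule of cost at most $hs$ with the following property. If we run it in a down-set $\cD$ on $n$ vertices, then to each outcome we can assign a family $\cG$ of sets, with sizes in $(r/2, r]$, such that:
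\begin{enumerate}[(A)]
    \item \label{prop:weight} $\E \, w_s(\cG) \le sn$;
    \item \label{prop:cover} every $A \notin \cD$ with $|A| \le r$ contains a member of $\cG$, or a conflict for $W$ of size at most $r/2$.
\end{enumerate}
\end{theorem}

Let us explain the difficulty. The set $W \cup T$ is never in $\cD$, so we cannot encode $(W, T)$ by simply adding $T$ to the outcome. If every proper subset of $T$ can be added, then we add all but one vertex and name that vertex separately. This is the switching used in \cite[Lemma 3.3]{CC}, and credited there to ChatGPT. In general, however, $T$ may contain a conflict which is only slightly smaller than $T$. Many vertices then cannot be added, and naming them one by one costs a factor of $n$ for each.

The new idea is to let the induction hypothesis name them. Move all but $j \approx r/16$ vertices of $T$ into the first round. What is left of $T$ is then, essentially, a conflict of size $j$. We follow the first round with the schedule for $j$, scaled down by a factor of $h$ so that its cost is negligible. Either this produces a conflict noticeably smaller than $T$, which is progress, or it finds a large piece of $T$ inside a family of small weight. In the latter case we name that piece and put the remaining vertices into a last round.

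Scaling down inflates the weight by about $h^j$, which we can afford as long as $j \le r / \log h$. Each application reduces the size of conflicts by about $j/4$, so $O(\log h)$ applications halve it. The induction therefore turns the constant $h$ into $O(\log h)$. This is smaller than $h$, and so no loss accumulates.

\begin{proof}[Proof of Theorem \ref{thm:halving}]
We use induction on $r$. For $r = 1$, take the empty schedule and let $\cG$ consist of all singletons. Suppose that $r \ge 2$ and that the theorem holds for all smaller values and all $s$. Set
$$
    j = \max\{1, \lfloor r/16 \rfloor\}, \qquad d = \lceil j/4 \rceil, \qquad \lambda = 2^9 s.
$$
Then $j < r$, and
\begin{equation} \label{eq:j}
    h^{j-1} \le 2^r, \qquad r/128 \le d \le \lceil j/2 \rceil, \qquad 2d \le \lfloor j/2 \rfloor + 2.
\end{equation}
Moreover, every integer $\ell > r/2$ satisfies $\ell - j \ge r/3$. For $j = 1$ this is because $\lfloor r/2 \rfloor \ge r/3$, and otherwise it follows from $j \le r/16$.

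Let $\sigma$ be the schedule given by the induction hypothesis for $j$ (as $r$) and $s/h$ (as $s$). Its cost is at most $s$. For a down-set $\cD'$ and an outcome $\bY$ of running $\sigma$ in $\cD'$, let $\cG(\cD', \bY)$ be the assigned family. Its members have size at most $j$, so
\begin{equation} \label{eq:inner}
    \E \, w_s(\cG(\cD', \bY)) \le h^j \, \E \, w_{s/h}(\cG(\cD', \bY)) \le h^{j-1} sn \le 2^r sn.
\end{equation}

Define a \emph{block} to be the schedule which consists of $\lambda$, followed by $\sigma$, followed by $s$. Its cost is at most $514 s$.

\begin{claim} \label{claim:block}
Let $r/2 < \ell \le r$ be an integer, and run a block in a down-set $\cD$. To each outcome we can assign a family $\cF$ of conflicts for $W$, each of size at most $\ell$, such that $\E \, w_s(\cF) \le 2^{-r} sn$ and every $A \notin \cD$ with $|A| \le \ell$ contains a member of $\cF$ or a conflict for $W$ of size at most $\ell - d$.
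\end{claim}

We first show that the claim implies the theorem. Run one block for each of the values $\ell = r, r - d, r - 2d, \ldots$ which exceed $r/2$. By \eqref{eq:j} there are at most $r/(2d) + 1 \le 65$ blocks, so the total cost is at most $65 \cdot 514 s \le hs$. Apply the claim to each block, with its value of $\ell$ and with the down-set $\cD_U$, where $U$ is the union of all earlier rounds.

Consider $A \notin \cD$ with $|A| \le r$. After the first block, $A$ contains a member of the first family $\cF$, or a set $T \notin \cD_U$ of size at most $r - d$. In the latter case the claim for the second block applies to $T$, and so on. In the end, $A$ contains a member of one of the families $\cF$, or a conflict for $W$ of size at most $r/2$. All members of these families are conflicts for the final set $W$. Hence \ref{prop:cover} holds if we let $\cG$ consist of those of size more than $r/2$. As there are at most $r$ blocks, $\E \, w_s(\cG) \le r 2^{-r} sn \le sn$, which is \ref{prop:weight}.

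\begin{proof}[Proof of Claim \ref{claim:block}]
Write an outcome of the block as $(X, \bY, Z)$, where $X$ is the first round, $\bY$ is the sequence of rounds of $\sigma$ and $Z$ is the last round. With $Y$ denoting the union of $\bY$, we have $W = X \cup Y \cup Z$. A \emph{fragment} is an inclusion-minimal member of the family
$$
    \{ A \setminus (X \cup Z) \colon A \notin \cD, \ |A| \le \ell \}.
$$
Every fragment is a conflict for $W$, and every $A \notin \cD$ with $|A| \le \ell$ contains a fragment. Let $\cF$ be the family of fragments $T$ such that
\begin{equation} \label{eq:free}
    W \cup B \in \cD \quad \text{for every } B \subseteq T \text{ with } |B| \le \ell - d.
\end{equation}
A fragment outside $\cF$ contains a conflict of size at most $\ell - d$, so it only remains to bound the weight of $\cF$. We do this by encoding each pair consisting of an outcome $(X, \bY, Z)$ and a set $T \in \cF$.

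\medskip
\noindent\textbf{Step 1. Changing the first round.}
Choose $A \notin \cD$ with $|A| \le \ell$ and $T = A \setminus (X \cup Z)$, and write
$$
    A \setminus X = T \cup P, \qquad \text{where } P \subseteq Z.
$$
As $T$ is a conflict, \eqref{eq:free} gives $|T| > \ell - d$, and hence $|P| \le d - 1$. Choose $S \subseteq T$ with $|S| = \ell - j \le \ell - d$, and put $X' = X \cup S$. By \eqref{eq:free} we have $X' \cup Y \in \cD$, so $\bY$ is a possible outcome of running $\sigma$ in $\cD_{X'}$. The set
$$
    A' = A \setminus X' = (T \setminus S) \cup P
$$
has size at most $j$ and does not belong to $\cD_{X'}$.

Suppose that $A'$ contains a set $B$ with $|B| \le j/2$ and $X' \cup Y \cup B \notin \cD$. Since $P \subseteq W$, the subset $S \cup (B \cap T)$ of $T$ is then a conflict for $W$. Its size is at most $\ell - j + \lfloor j/2 \rfloor \le \ell - d$, contradicting \eqref{eq:free}. Therefore, by property \ref{prop:cover} of $\sigma$, the set $A'$ contains some $G \in \cG(\cD_{X'}, \bY)$.

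\medskip
\noindent\textbf{Step 2. Changing the last round.}
We have $G \subseteq (T \setminus S) \cup Z$. Put
$$
    Z' = \big( (T \setminus S) \cup Z \big) \setminus G.
$$
As $|G| > j/2$ and $|P| \le d - 1$, \eqref{eq:j} gives $|G \cap T| \ge \lfloor j/2 \rfloor + 2 - d \ge d$. Thus $|T \setminus G| \le \ell - d$ and, again by \eqref{eq:free},
$$
    X' \cup Y \cup Z' \subseteq W \cup (T \setminus G) \in \cD.
$$
So $(X', \bY, Z')$ is a possible outcome of the block. Since $T$ is disjoint from $X \cup Z$, we have $|X'| = |X| + |S|$ and $|Z'| = |Z| + |T| - |S| - |G|$. Lemma \ref{lemma:process}\ref{item:insert} now yields
\begin{equation} \label{eq:switch}
    \Pr[(X, \bY, Z)] \cdot s^{|T|} \le (s/\lambda)^{\ell - j} \cdot \Pr[(X', \bY, Z')] \cdot s^{|G|}.
\end{equation}

\medskip
\noindent\textbf{Step 3. Decoding.}
We show that each tuple $(X', \bY, Z', G)$ arises from at most $2^\ell$ pairs. The tuple determines the set
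$$
    X' \cup Z' \cup G = X \cup Z \cup T,
$$
which contains $A$. Fix a subset $A^* \notin \cD$ of this set with $|A^*| \le \ell$, in a way which depends only on the tuple. Then $A^* \setminus (X \cup Z) \subseteq T$, and equality holds by the minimality of $T$. Hence $T \subseteq A^*$, which leaves at most $2^\ell$ choices for $T$. Once $T$ is known, so are $X = X' \setminus T$ and $Z = (Z' \cup G) \setminus T$.

\medskip
Finally, sum \eqref{eq:switch} over all outcomes and all $T \in \cF$. By Step 3,
$$
    \E \, w_s(\cF) \le 2^\ell (s/\lambda)^{\ell - j} \sum_{(X', \bY, Z')} \Pr[(X', \bY, Z')] \cdot w_s(\cG(\cD_{X'}, \bY)),
$$
where the sum is over all possible outcomes. Conditioned on the first round being $X'$, the sequence $\bY$ is a run of $\sigma$ in $\cD_{X'}$, so the sum is at most $2^r sn$ by \eqref{eq:inner}. As $\ell - j \ge r/3$ and $s/\lambda = 2^{-9}$, we obtain $\E \, w_s(\cF) \le 2^r \cdot 2^{-3r} \cdot 2^r sn = 2^{-r} sn$.
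\end{proof}

This completes the induction.
\end{proof}

Halving $\log r$ times leaves only conflicts which are single vertices.

\begin{lemma} \label{lemma:one}
Let $r \ge 2$, $q > 0$ and $0 < \eps < 1$. For every down-set $\cD$ on $n$ vertices there exist $W \in \cD$ with $|W| \le 2^{22} \eps^{-1} q n \log r$, and a family $\cG$ of sets of size at least $2$ with $w_q(\cG) \le \eps q n / 2$, such that every $A \notin \cD$ with $|A| \le r$ contains a member of $\cG$ or a vertex $x$ with $W \cup \{x\} \notin \cD$.
\end{lemma}
\begin{proof}
Let $\theta = \eps/12$ and $s = q/\theta$. Put $r_0 = r$ and $r_{i+1} = \lfloor r_i/2 \rfloor$, so that $r_k = 1$ for $k = \lfloor \log r \rfloor$. Run the schedules from Theorem \ref{thm:halving} for $r_0, \ldots, r_{k-1}$ one after another. Apply the theorem to the $i$-th of them with the down-set $\cD_U$, where $U$ is the union of all earlier rounds, and let $\cG_i$ be the resulting family. Let $\cG = \cG_0 \cup \dots \cup \cG_{k-1}$. By repeated use of \ref{prop:cover}, every $A \notin \cD$ with $|A| \le r$ contains a member of $\cG$ or a conflict for $W$ of size $1$.

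Members of $\cG_i$ have size at least $r_{i+1} + 1 \ge 2$. As $r_1, \ldots, r_k$ are distinct positive integers, \ref{prop:weight} gives
$$
    \E \, w_q(\cG) \le \sum_{i = 0}^{k-1} \theta^{r_{i+1} + 1} sn \le 2 \theta q n.
$$
By Lemma \ref{lemma:process}\ref{item:size} we also have $\E|W| \le hsn \log r$. By Markov's inequality, there is an outcome for which $w_q(\cG) \le 6 \theta qn = \eps qn/2$ and $|W| \le 3hsn \log r \le 2^{22} \eps^{-1} qn \log r$.
\end{proof}

To obtain containers we repeatedly ask whether the independent set contains a given set $W$. Queries of this kind were introduced in \cite{CS}.

\begin{proof}[Proof of Theorem \ref{thm:containers}]
Let $\cD^1$ be the down-set of all independent sets of $\cH$. As long as $\cD^i$ is nonempty, let $W^i$ and $\cG^i$ be given by Lemma \ref{lemma:one} for $\cD^i$, and define
$$
    C^i = \{ x \in V \colon W^i \cup \{x\} \in \cD^i \}, \qquad \cD^{i+1} = \{ D \in \cD^i \colon W^i \not\subseteq D \}.
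$$
The family $\cD^{i+1}$ is closed under taking subsets and does not contain $W^i$, so we eventually reach the empty family. No edge of $\cH$ belongs to $\cD^i$, and hence $\cG^i$ covers $\cH[C^i]$.

Given an independent set $I$, let $i$ be the smallest index with $W^i \subseteq I$. It exists because $I$ leaves the sequence $\cD^1, \cD^2, \ldots$ at some point. Then $I \in \cD^i$, so $W^i \cup \{x\} \in \cD^i$ for all $x \in I$. That is, $I \subseteq C^i$.

If $|C^i| \ge n/2$ then $w_q(\cG^i) \le \eps q |C^i|$, and we stop with the container $C^i$. Otherwise we repeat the whole procedure with $\cH[C^i]$ in place of $\cH$. Let $S \subseteq I$ be the union of the sets $W^i$ selected along the way. The number of vertices at least halves with each repetition, so $|S| \le 2^{23} \eps^{-1} qn \log r$. Running the procedure with $S$ in place of $I$ selects the same index each time. The final container therefore depends only on $S$, and we call it $C(S)$. Let $\cS$ be the family of all sets $S$ obtained in this way.
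\end{proof}

\section{From containers to probabilities}
\label{sec:probability}

For a hypergraph $\cH$ and $0 < p < 1$, write
$$
    \Lambda_p(\cH) = - \ln \Pr[V_p \text{ is independent}].
$$
A union bound over containers proves Theorem \ref{thm:prob} up to an additive error in the exponent.

\begin{lemma} \label{lemma:additive}
For every $\gamma \in (0,1)$ there exists $K_\gamma$ such that the following holds. Let $r \ge 2$, let $\cH$ be an $r$-bounded hypergraph on $n$ vertices, and let $0 < K_\gamma q \log r \le p < 1$. Then there is $C \subseteq V$ with
$$
    p |V \setminus C| \le \Lambda_p(\cH) + \gamma p n
$$
such that $\cH[C]$ has a cover of $q$-weight at most $\gamma qn$ by sets of size at least $2$.
\end{lemma}
\begin{proof}
Choose $\theta \in (0,1]$ with $(e/\theta)^\theta \le e^\gamma$, and set $K_\gamma = 2^{23}/(\gamma \theta)$. Apply Theorem \ref{thm:containers} with $\gamma$ (as $\eps$), so that $|S| \le \theta pn$ for all $S \in \cS$, and let $C$ be a largest container. By \eqref{eq:sum},
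$$
    e^{-\Lambda_p(\cH)} \le \sum_{S \in \cS} p^{|S|} (1-p)^{|V \setminus C(S)|} \le e^{\gamma pn - p|V \setminus C|}. \qedhere
$$
\end{proof}

The error $\gamma pn$ is harmless if $\Lambda_p(\cH)$ has order $pn$. When $\Lambda_p(\cH) = \delta pn$ for a small $\delta$, we overlay many copies of $\cH$ so that each vertex lies in about $1/\delta$ of them, which brings us back to the previous case. The copies will overlap so little that no set of two or more vertices can help to cover two of them. Single vertices can still be shared. To control these we replace each vertex of $\cH$ with many clones, a device also used for thresholds in \cite{PR}, and show that few vertices lose almost all of their clones.

\begin{proof}[Proof of Theorem \ref{thm:prob}]
We may assume that $\cH$ has an edge and that $p < 1$. Write $\Lambda_p(\cH) = \delta pn$, where $\delta > 0$. It suffices to show that if $0 < \eps \le 1/24$, $\gamma = \eps^3$ and $p \ge \eps^{-1} K_\gamma q \log r$, then
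\begin{equation} \label{eq:goal}
    \tau_q(\cH) \le (1 + 10 \eps) \delta q n.
\end{equation}
If $\delta \ge \eps$, take the cover of $\cH[C]$ from Lemma \ref{lemma:additive} and add the singletons in $V \setminus C$. This gives $\tau_q(\cH) \le (\delta + 2\gamma) qn$, which implies \eqref{eq:goal}. From now on suppose that $\delta < \eps$, and set
$$
    M = \lfloor \eps / \delta \rfloor, \qquad B = \lceil 3 n^2 M / \eps \rceil, \qquad N = (nB)^{M-1}.
$$
Note that $\eps/2 \le M\delta \le \eps$.

Let $\Omega = (V \times [B])^M$, and denote the $i$-th coordinate of $\omega \in \Omega$ by $\omega_i = (v_i(\omega), b_i(\omega))$. For $i \in [M]$ and $b \in [B]$, let $\Omega_{i,b} = \{ \omega \colon b_i(\omega) = b \}$. The $N$ elements with $\omega_i = (v, b)$ are the \emph{clones} of $v$ in $\Omega_{i,b}$. Call a subset of $\Omega_{i,b}$ \emph{clean} if any two distinct elements $\omega, \omega'$ of it satisfy $b_{i'}(\omega) \ne b_{i'}(\omega')$ for all $i' \ne i$. Let $\cH_{i,b}$ consist of the clean subsets of $\Omega_{i,b}$ which $v_i$ maps bijectively onto an edge of $\cH$. Finally, let $\cH^*$ be the union of all $MB$ hypergraphs $\cH_{i,b}$. It is $r$-bounded.

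Put $p^* = p/N$ and $q^* = q/(\eps N)$. The set of vertices which have a clone in $\Omega_{p^*} \cap \Omega_{i,b}$ includes each $v \in V$ independently with probability at most $p$. Hence $\Lambda_{p^*}(\cH_{i,b}) \le \delta pn$ and, by Harris's inequality,
$$
    \Lambda_{p^*}(\cH^*) \le MB \delta pn = M\delta \, p^* |\Omega|.
$$
Apply Lemma \ref{lemma:additive} to $\cH^*$, $p^*$ and $q^*$. We obtain $C \subseteq \Omega$, and a cover $\cG$ of $\cH^*[C]$ by sets of size at least $2$, such that
\begin{equation} \label{eq:big}
    \rho := \frac{|\Omega \setminus C|}{|\Omega|} \le M\delta + \gamma \le (1 + \eps) M\delta \qquad \text{and} \qquad w_{q^*}(\cG) \le \gamma q^* |\Omega| = \eps^2 q n B.
\end{equation}

Let $X_{i,b}$ be the set of $v \in V$ which have fewer than $\eps N$ clones in $\Omega_{i,b} \cap C$. Let $\cG_{i,b}$ be the family of members of $\cG$ which are contained in an edge of $\cH_{i,b}$. A clean set of size at least $2$ determines the pair $(i,b)$, so the families $\cG_{i,b}$ are pairwise disjoint.

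\begin{claim} \label{claim:pullback}
For all $i$ and $b$ we have $\tau_q(\cH) \le q|X_{i,b}| + 2 w_{q^*}(\cG_{i,b})$.
\end{claim}
\begin{proof}
For each $v \in V \setminus X_{i,b}$, independently, choose a uniformly random clone $\phi(v) \in \Omega_{i,b} \cap C$. For $i' \ne i$, only a $1/B$ fraction of all clones of a vertex have a prescribed value of $b_{i'}$. The image of $\phi$ therefore fails to be clean with probability at most $n^2 M/(\eps B) \le 1/3$.

Let $\cG'$ be the family of sets $T \subseteq V \setminus X_{i,b}$ with $\phi(T) \in \cG_{i,b}$. Each $G \in \cG_{i,b}$ lies in the image of $\phi$ with probability at most $(\eps N)^{-|G|}$, so $\E \, w_q(\cG') \le w_{q^*}(\cG_{i,b})$. By Markov's inequality we can fix $\phi$ with a clean image and $w_q(\cG') \le 2 w_{q^*}(\cG_{i,b})$. If an edge $A$ of $\cH$ avoids $X_{i,b}$, then $\phi(A)$ is an edge of $\cH_{i,b}$ inside $C$, and so it contains a member of $\cG_{i,b}$. Thus $\cG'$, together with the singletons in $X_{i,b}$, covers $\cH$.
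\end{proof}

It remains to bound the sizes of the sets $X_{i,b}$. Choose $\omega \in \Omega$ uniformly at random, and let $\xi$ be the number of $i \in [M]$ such that $v_i(\omega) \in X_{i, b_i(\omega)}$. Then $\xi$ is a sum of independent indicator variables, so
$$
    \mu := \E \, \xi = \frac{1}{nB} \sum_{i, b} |X_{i,b}| \qquad \text{and} \qquad \E \, \xi^2 \le \mu + \mu^2.
$$
Conditioned on the $i$-th of these events, $\omega \notin C$ with probability at least $1 - \eps$. By the Cauchy--Schwarz inequality,
$$
    (1 - \eps)^2 \mu^2 \le \big( \E[\xi \cdot \mathbf{1}_{\omega \notin C}] \big)^2 \le \rho (\mu + \mu^2).
$$
As $\rho \le 2\eps$, this and \eqref{eq:big} give $\mu \le \rho / (1 - 4\eps) \le (1 + 6\eps) M\delta$. Summing Claim \ref{claim:pullback} over all $i$ and $b$, and using $\eps \le 2M\delta$, we get
$$
    MB \, \tau_q(\cH) \le qnB (\mu + 2\eps^2) \le (1 + 10\eps) M\delta \, qnB,
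$$
which is \eqref{eq:goal}.
\end{proof}

\section{Concluding remarks}
\label{sec:concluding}

Theorem \ref{thm:prob} also says how many vertices one has to delete from $V_p$ to destroy all edges of $\cH$. Deleting one vertex from each member of an optimal cover which appears in $V_p$ shows that $\tau_p(\cH)$ deletions suffice in expectation. Conversely, let $t = (p/q) \tau_q(\cH)$, where $p \ge K q \log r$ for a large enough absolute constant $K$. If $t/8$ deletions suffice, then keeping each vertex of $V_p$ with probability $1/2$ gives an independent set with probability at least $2^{-t/8}$. Theorem \ref{thm:prob}, applied with $\eps = 1/4$ and $p/2$, shows that this happens with probability at most $e^{-3t/8}$. So with probability at least $1 - e^{-t/4}$, more than $t/8$ deletions are needed. This is a resilience version of the Kahn--Kalai conjecture, valid in every hypergraph.

In applications, what is left to do is the deterministic task of bounding $\tau_q$ from below, that is, of finding an edge which avoids a given family of small weight. For copies of a fixed graph this is a first moment computation. For large structures it can be considerably harder, and it would be interesting to determine $\tau_q$ for the copies of an arbitrary spanning graph. We have also made no attempt to optimise the constants, and our containers are not efficiently computable.

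\appendix
\section{Proof of Corollary \ref{cor:KLR}}

The computation, including the use of a function $\delta$ rather than a constant, follows \cite[Lemma 2.1]{Nen}. Set
$$
    \delta(x) = \frac{\lambda}{2e} \left( \frac{\beta}{2} \right)^{2/(\lambda x)}.
$$
Choose $0 < \theta \le \lambda \eps / 2$ with $(e/\theta)^\theta \le 2$, and let $K = 2^{23}/(\eps \theta)$. Apply Theorem \ref{thm:containers}, so that $|S| \le \theta m$ for all $S \in \cS$.

Fix $S \in \cS$ and let $C = C(S)$. As $\tau_q(\cH[C]) \le \eps qn$, the set $C$ is not $(\cQ, \delta)$-dense. Hence there is $Q \in \cQ$, of size $xn$ for some $x \ge \eps$, with $|C \cap Q| < \delta(x) xn$. A $(\cQ, \lambda)$-lower-regular set $I$ of size $m$ with $S \subseteq I \subseteq C$ has at least $\lambda x m - \theta m \ge \lambda x m / 2$ elements in $(C \cap Q) \setminus S$. Put $\ell = \lceil \lambda x m / 2 \rceil$. A uniformly random set of size $m$ contains $S$ and $\ell$ further elements of $C \cap Q$ with probability at most
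$$
    \binom{|C \cap Q|}{\ell} \left( \frac{m}{n} \right)^{|S| + \ell} \le \left( \frac{m}{n} \right)^{|S|} \left( \frac{2e \delta(x)}{\lambda} \right)^{\ell} \le \left( \frac{m}{n} \right)^{|S|} \left( \frac{\beta}{2} \right)^m.
$$
Sum over $S \in \cS$, using \eqref{eq:sum} with $p = m/n$. The probability that the random set is both $(\cQ, \lambda)$-lower-regular and independent is at most $(e/\theta)^{\theta m} (\beta/2)^m \le \beta^m$. \qed

\end{document}
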